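\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}[1]{\,\mathrm{d}#1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Kuttler's perimeter problem]{Kuttler's perimeter problem for the biharmonic
Steklov eigenvalue on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first biharmonic Steklov eigenvalue determines the best constant in the $L^2$
estimate of a harmonic function by its boundary values. It is shown that the disk is its
unique minimizer among convex planar domains of given perimeter. This proves a conjecture
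of Antunes and Gazzola that goes back to a question of Kuttler. It is also shown that the
eigenvalue is strictly decreasing under inclusion of convex planar domains. The proofs use a
subharmonic function related to the curvature identity behind Babu\v{s}ka's paradox and comparison domains
whose new curvature is carried by circular arcs. The optimality of the disk extends neither
to simply connected domains nor to convex domains in higher dimensions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kuttler's problem}
A problem raised by Kuttler in 1972, cf.~\cite{Kut72}, asks which domains $\om\subset\R^2$
of given perimeter $L(\om)$ minimize
\begin{equation}\label{eq:def}
d(\om)=\inf\Big\{\int_\om|\Delta v|^2\dv{x}\;:\; v\in V(\om),\
\int_{\p\om}|\p_\nu v|^2\dv{s}=1\Big\}.
\end{equation}
Here $V(\om)=H^2(\om)\cap H^1_0(\om)$ is the set of deflections of a simply supported plate
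and $\nu$ is the outer unit normal. The number $d(\om)$ is the first eigenvalue of the
Steklov problem
\[
\Delta^2u=0 \ \text{ in }\om,\qquad u=0,\quad \Delta u=d\,\p_\nu u \ \text{ on }\p\om,
\]
cf.~\cite{KutSig68,Pay70}. It enters criteria for the positivity of deflections of hinged
plates, cf.~\cite{GazSwe08}. By Fichera's duality principle \cite{Fic55,BuFeGa09}, the
quantity $1/d(\om)$ is the best constant in the estimate of $\int_\om k^2\dv{x}$ by
$\int_{\p\om}k^2\dv{s}$ for harmonic functions~$k$.

Kuttler found that a square has a smaller eigenvalue than the disk of equal area, and he
suggested that the disk is optimal if the perimeter is prescribed instead. Bucur, Ferrero,
and Gazzola \cite{BuFeGa09} refuted this for general domains by means of annuli with small
holes. For convex domains, Antunes and Gazzola \cite{AntGaz13} proved that a minimizer
exists and conjectured, on the basis of numerical experiments, that it is the disk. We refer
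to \cite{BucGaz11,AntGaz13} for the problem with prescribed area, which is not addressed here.

\subsection{Optimality of the disk}
We prove the conjecture of Antunes and Gazzola. Theorem~\ref{thm:main} states that every
bounded convex domain $\om\subset\R^2$ satisfies
\begin{equation}\label{eq:main}
d(\om)\,L(\om)\ge 4\pi,
\end{equation}
with equality if and only if $\om$ is a disk. No regularity, symmetry, or closeness to a disk
is assumed. Consequently, harmonic functions on convex planar domains obey the sharp estimate
\begin{equation}\label{eq:harm}
\int_\om k^2\dv{x}\le\frac{L(\om)}{4\pi}\int_{\p\om}k^2\dv{s}.
\end{equation}
For $k=1$ this is the isoperimetric inequality. For the modulus of a holomorphic function it
follows from Carleman's inequality \cite{Car21} on all smooth simply connected domains, but for
harmonic functions it is false in that class. We also prove that $d(\om')<d(\om)$ for convex
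planar domains $\om\subsetneq\om'$, which seems to be new. The annuli of \cite{BuFeGa09} show that
this fails without convexity.

Earlier lower bounds involve other geometric quantities. Payne \cite{Pay70} proved that
\begin{equation}\label{eq:payne}
d(\om)\ge 2/w(\om)
\end{equation}
for convex domains with minimal width $w(\om)$. If the boundary curvature satisfies
$\kappa\ge\kappa_0>0$ then $d(\om)\ge2\kappa_0$, cf.~\cite{Pay70,FeGaWe05}, and Raulot and Savo
\cite{RauSav15} refined this estimate using the inradius. Since $L(\om)\le2\pi/\kappa_0$,
the inequality~\eqref{eq:main} contains the bound $2\kappa_0$. It also shows that the disk
minimizes $d$ among convex domains of given diameter, because
$L(\om)\le\pi\operatorname{diam}\om$.

\subsection{The curvature term}
Our proof involves a curvature term that also appears in the explanation of Babu\v{s}ka's paradox \cite{BabPit90} given by
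Bartels, Bonito, Hornung, and Neunteufel in \cite{BBHN25}. That explanation rests on the classical identity
\begin{equation}\label{eq:gauss}
\int_\om|\Delta v|^2-|D^2v|^2\dv{x}=2\int_\om\det D^2v\dv{x}
=\int_{\p\om}\kappa\,|\p_\nu v|^2\dv{s}
\end{equation}
for $v\in V(\om)$. Curvature that is concentrated in corners does not contribute to the boundary
term, since the gradient vanishes there. The term is therefore lost under polygonal
approximation, while curved arcs retain it.

The eigenvalue $d$ itself is not subject to the paradox, cf.~\cite{BuFeGa09}, but the same term
controls its first variation. From the minimizer $u$ in~\eqref{eq:def} we obtain a subharmonic
function, which is related to a version of~\eqref{eq:gauss} with the weight $1/|\Delta u|$. Its boundary
behavior shows that if a smooth convex domain with positive curvature is enlarged with normal
velocity $\phi\ge0$, then
\begin{equation}\label{eq:formal}
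(\log d)'\le-\int_{\p\om}\phi\,\kappa\,|\p_\nu u|^2\dv{s},\qquad
L'=\int_{\p\om}\phi\,\kappa\dv{s}.
\end{equation}
If a minimizer of $dL$ were of this type, it would satisfy $|\p_\nu u|^2\le1/L$. The normalization
of $u$ would force equality, and \eqref{eq:main} would follow from the isoperimetric inequality.

\subsection{Comparison using circular arcs}
A minimizer is only known to be convex, and here the mechanism of the paradox interferes. On a
polygon the first integral in~\eqref{eq:formal} vanishes although the perimeter grows. We place
the relevant curvature on arcs, which resembles the remedy by curved boundaries discussed in
\cite{BBHN25}. We take a small disk that touches $\p\om$ from the inside, enlarge it slightly, and form the
convex hull with $\om$. The new curvature then lies on a circle, where Poisson's formula bounds
$|\p_\nu u|$ from below. This bound survives uniform convergence of eigenfunctions and becomes
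sharp almost everywhere as the disk shrinks. No regularity theory for optimal domains is needed.

\subsection{Outline}
Section~\ref{sec:eigen} collects properties of eigenfunctions on convex domains. The weighted
curvature identity and the estimate~\eqref{eq:formal} are derived in Section~\ref{sec:var}.
Section~\ref{sec:caps} contains the comparison argument and the proofs of the main results.
In Section~\ref{sec:fail} we show that convexity and the restriction to the plane are both needed.

\section{Eigenfunctions on convex domains}\label{sec:eigen}

\subsection{Convex domains}
Let $\cK$ be the class of nonempty bounded open convex subsets of $\R^2$. With
$e(\theta)=(\cos\theta,\sin\theta)$, the support function of $\om\in\cK$ is
$H(\theta)=\sup_{x\in\om}x\cdot e(\theta)$, $\theta\in\R/2\pi\mathbb{Z}$. We use the
following standard facts, cf.~\cite{Sch14}. We have $H''+H\ge0$ in the sense of distributions and
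\[
L(\om)=\int_0^{2\pi}H\dv{\theta}.
\]
Inclusion of domains corresponds to the pointwise order of support functions. We write
$\om_j\to\om$ if the support functions converge uniformly. In this case the length measures on
$\p\om_j$ converge weakly to that on $\p\om$.

The subclass $\cK_+$ consists of the domains with $H\in C^\infty$ and $H''+H>0$. Their boundaries
are smooth curves, parametrized by $x(\theta)=He+H'e'$, with normal $e(\theta)$ and
$\kappa\dv{s}=\mathrm{d}\theta$. We identify functions on $\p\om$ with functions of $\theta$ in this way.
Let $\eta_\eps\ge0$ be a mollifier with unit integral and support in $[-\eps,\eps]$. For
$\om\in\cK$ we let $\om^\eps\in\cK_+$ be the domain with support function $\eta_\eps*H+\eps$.
This regularization preserves inclusions, and $\om^\eps\to\om$ as $\eps\to0$.

For $\om\in\cK$ and $f\in L^2(\om)$ there is a unique $v\in V(\om)$ with $-\Delta v=f$, and
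\begin{equation}\label{eq:h2}
\|D^2v\|_{L^2(\om)}\le\|\Delta v\|_{L^2(\om)},
\end{equation}
cf.~\cite[Chapter~3]{Gri85} and~\eqref{eq:gauss}. The trace of $\nabla v$ equals
$(\p_\nu v)\nu$, and $\p_\nu v\le0$ if $v\ge0$. The functions $v$ and $\Delta v$ are extended by
zero to $\R^2$.

\subsection{Continuity}
The results of this subsection are essentially known, cf.~\cite{BuFeGa09,BucGaz11}. We give
proofs because we need the uniform convergence of eigenfunctions.

\begin{lemma}[Compactness]\label{lem:comp}
Let $\om_j\to\om$ in $\cK$ and let $v_j\in V(\om_j)$ be such that $\|\Delta v_j\|_{L^2}$ is
bounded. Then there exists $v\in V(\om)$ such that, for a subsequence, $v_j\to v$ uniformly,
$\Delta v_j\rightharpoonup\Delta v$ in $L^2(\R^2)$, and
$\|\p_\nu v_j\|_{L^2(\p\om_j)}\to\|\p_\nu v\|_{L^2(\p\om)}$.
\end{lemma}

\begin{proof}
We may assume that $B_r(0)\subset\om_j\subset B_{1/r}(0)$ for some $r>0$. The domains are then
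uniformly Lipschitz and admit uniformly bounded extension operators, cf.~\cite{Che75}.
By~\eqref{eq:h2} and Poincar\'e's inequality, the $v_j$ have extensions $w_j$ that are bounded
in $H^2(\R^2)$ and supported in a fixed ball. A subsequence converges to some $w$ weakly in
$H^2$, strongly in $H^1$, and uniformly. Hence $w=0$ on $\p\om$, and $v=w|_\om\in V(\om)$ has the
first two properties.

Since $x\cdot\nu\ge r$ on $\p\om_j$, the divergence theorem for the field $|F|^2x$ gives
\[
\int_{\p\om_j}|F|^2\dv{s}\le c\,\|F\|_{L^2(\R^2)}\|F\|_{H^1(\R^2)}
\]
with $c$ independent of $j$, and the same holds on $\p\om$. In particular,
$\|\nabla w_j-\nabla w\|_{L^2(\p\om_j)}\to0$. Moreover,
$\|F\|_{L^2(\p\om_j)}\to\|F\|_{L^2(\p\om)}$ for $F\in C_c^\infty(\R^2;\R^2)$. By density and the
uniform estimate this extends to $F=\nabla w$, which proves the third property.
\end{proof}

\begin{proposition}[Eigenfunctions]\label{prop:eigen}
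(i) For $\om\in\cK$ the minimizer $u$ in~\eqref{eq:def} exists and is unique up to its sign. The
sign can be chosen such that $h=-\Delta u$ is a positive harmonic function and $u>0$ in $\om$.
We call $u$ the eigenfunction of $\om$ and set $g=-\p_\nu u\ge0$. \\
(ii) If $\om_j\to\om$ in $\cK$, then $d(\om_j)\to d(\om)$ and the eigenfunctions converge uniformly. \\
(iii) If $\om\in\cK_+$, then $u\in C^\infty(\overline\om)$ and $h=d(\om)\,g>0$ on $\p\om$.
\end{proposition}

\begin{proof}
(i) The solution of $-\Delta v=1$ in $V(\om)$ has a nonzero normal derivative, so the admissible
set is not empty. Lemma~\ref{lem:comp} with $\om_j=\om$ provides a minimizer, and thus $d(\om)>0$.
The multiples of minimizers form the linear space of all $u\in V(\om)$ with
\begin{equation}\label{eq:EL}
\int_\om\Delta u\,\Delta v\dv{x}=d(\om)\int_{\p\om}\p_\nu u\,\p_\nu v\dv{s}
\qquad\text{for all }v\in V(\om).
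\end{equation}
For a minimizer $u$ the function $h=-\Delta u$ is therefore harmonic. Let $w\in V(\om)$ solve
$-\Delta w=|h|$. Then $w\pm u\ge0$, so that $|\p_\nu w|\ge|\p_\nu u|$. Hence $w$ is a minimizer as
well and $|h|$ is harmonic. By the strong maximum principle $h$ has no zeros. The linear map
$u\mapsto\Delta u(x_0)$, for a fixed $x_0\in\om$, is thus injective on the solution space
of~\eqref{eq:EL}, which is consequently one-dimensional. If $h>0$ then $u>0$.

(ii) Let $v_j\in V(\om_j)$ solve $-\Delta v_j=h$ in $\om_j$, with $h$ extended by zero. Every limit
given by Lemma~\ref{lem:comp} equals $u$, so that $\|\p_\nu v_j\|_{L^2(\p\om_j)}\to1$ and
$\limsup d(\om_j)\le d(\om)$. The lemma can therefore be applied to every subsequence of the
eigenfunctions $u_j$. Each limit $v$ is admissible in~\eqref{eq:def} and satisfies $-\Delta v\ge0$,
and $\|\Delta v\|_{L^2}^2\le\liminf d(\om_j)$ along the subsequence. Hence $v=u$, and the
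assertions follow.

(iii) Equation~\eqref{eq:EL} states that $h$ is the very weak solution of the Dirichlet problem for
the Laplace equation with boundary values $d(\om)g$. If $u\in H^m(\om)$ with $m\ge2$, then
$g\in H^{m-3/2}(\p\om)$, so that $h\in H^{m-1}(\om)$ and $u\in H^{m+1}(\om)$. Thus $u$ is smooth,
and $g>0$ by Hopf's lemma.
\end{proof}

\section{Curvature identity and first variation}\label{sec:var}
Throughout this section $\om\in\cK_+$, $d=d(\om)$, and $u$, $h$, $g$ are as in
Proposition~\ref{prop:eigen}. On $\p\om$ we have $\nabla u=-g\nu$ and
$\Delta u=\p_\nu^2u+\kappa\,\p_\nu u$. This gives $\p_\nu^2u=-h+\kappa g$ and
\begin{equation}\label{eq:normal}
\p_\nu|\nabla u|^2=2g\,(h-\kappa g).
\end{equation}

\subsection{Weighted identity}
We consider the trace-free part $A=D^2u+\frac h2 I_{2\times2}$ of the Hessian, which satisfies
\begin{equation}\label{eq:A}
|A|^2=|D^2u|^2-\tfrac12h^2=\tfrac12|\Delta u|^2-2\det D^2u,
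\end{equation}
and the function
\[
P=\frac{|\nabla u|^2}{h}+u-\frac{h}{d^2}\in C^\infty(\overline\om).
\]
For constant $h$ it reduces to the auxiliary function of the torsion problem used by
Weinberger~\cite{Wei71}.

\begin{proposition}[Boundary inequality]\label{prop:P}
We have
\[
\Delta P=\frac2h\,\Big|A-\frac{\nabla u\otimes\nabla h}{h}\Big|^2\ \text{ in }\om,
\qquad P=0\ \text{ on }\p\om.
\]
Moreover, at every point of $\p\om$,
\begin{equation}\label{eq:key}
d\,h-2\,\p_\nu h-2\kappa h=d^2\,\p_\nu P\ge0.
\end{equation}
\end{proposition}

\begin{proof}
Since $\Delta u=-h$ and $\Delta h=0$, we have
$\Delta|\nabla u|^2=2|D^2u|^2-2\nabla u\cdot\nabla h$ and $\Delta(1/h)=2|\nabla h|^2/h^3$.
The product rule yields
\[
\Delta P=\frac2h|D^2u|^2-\frac2h\nabla u\cdot\nabla h-\frac4{h^2}(D^2u\nabla u)\cdot\nabla h
+\frac2{h^3}|\nabla u|^2|\nabla h|^2-h.
\]
By~\eqref{eq:A} the first and the last term add up to $2|A|^2/h$. The second and the third term add
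up to $-4(A\nabla u)\cdot\nabla h/h^2$. This proves the formula for $\Delta P$.

On $\p\om$ we have $u=0$ and $|\nabla u|=g=h/d$, so that $P=0$. The maximum principle gives
$P\le0$ in $\om$ and hence $\p_\nu P\ge0$. Finally, using~\eqref{eq:normal},
\[
\p_\nu P=\frac{2g(h-\kappa g)}{h}-\frac{g^2}{h^2}\p_\nu h-g-\frac{\p_\nu h}{d^2}
=g-\frac{2\kappa g^2}{h}-\frac{2\,\p_\nu h}{d^2},
\]
and inserting $g=h/d$ proves~\eqref{eq:key}.
\end{proof}

\begin{remark}
Integration of $\Delta P$ leads to
\[
\int_\om\frac2h\,\Big|A-\frac{\nabla u\otimes\nabla h}{h}\Big|^2\dv{x}
=\int_\om\frac{|\Delta u|^2}{h}\dv{x}-2\int_{\p\om}\frac{\kappa\,|\p_\nu u|^2}{h}\dv{s}.
\]
If the weight $h$ is replaced by a constant, this becomes~\eqref{eq:gauss}. The weight makes the
boundary values of $P$ vanish, and this turns an integral relation into the pointwise
inequality~\eqref{eq:key}. The dimension enters through~\eqref{eq:A}.
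\end{remark}

\subsection{First variation}
Formulas for the shape derivative of $d$ can be found in \cite{Buo16,Las17}. We only need a
one-sided estimate, which follows from a test function. The symbol $D^+$ denotes the upper right
Dini derivative.

\begin{proposition}[Outward variations]\label{prop:var}
Let $\om\in\cK_+$ have the support function $H$ and let $\phi\ge0$ be smooth and
$2\pi$-periodic. For small $|t|$ let $\om_t\in\cK_+$ be the domain with support function
$H+t\phi$. Then
\[
D^+\log d(\om_t)\big|_{t=0}\le-\int_{\p\om}\phi\,\kappa\,g^2\dv{s}
=-\int_0^{2\pi}\phi\,g^2\dv{\theta}.
\]
\end{proposition}

\begin{proof}
We choose $X\in C_c^\infty(\R^2;\R^2)$ with $X(x(\theta))=\phi e+\phi'e'$. For small $|t|$ the
diffeomorphism $\Phi_t=\operatorname{id}+tX$ maps $\om$ onto $\om_t$, and $X\cdot\nu=\phi$ on
$\p\om$. In this proof we extend $u$ smoothly to $\R^2$, and we set
\[
u_t=u\circ\Phi_t^{-1},\qquad N(t)=\int_{\om_t}|\Delta u_t|^2\dv{x},\qquad
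M(t)=\int_{\p\om_t}|\nabla u_t|^2\dv{s}.
\]
Then $u_t\in V(\om_t)$ and $d(\om_t)\le N(t)/M(t)$, with $N(0)=d$ and $M(0)=1$. The derivative of
$u_t$ at $t=0$ is $\dot u=-X\cdot\nabla u$, which equals $\phi g$ on $\p\om$. The transport
formulas for domain and boundary integrals, cf.~\cite[Chapter~5]{HenPie18}, together with Green's
identity and~\eqref{eq:normal}, give
\[\begin{split}
N'(0)&=-2\int_\om h\,\Delta\dot u\dv{x}+\int_{\p\om}\phi h^2\dv{s}\\
&=\int_{\p\om}-2h\,\p_\nu\dot u+\phi\,\big(2g\,\p_\nu h+h^2\big)\dv{s},\\
M'(0)&=\int_{\p\om}2\nabla u\cdot\nabla\dot u
+\phi\,\big(\p_\nu|\nabla u|^2+\kappa g^2\big)\dv{s}\\
&=\int_{\p\om}-2g\,\p_\nu\dot u+\phi\,\big(2gh-\kappa g^2\big)\dv{s}.
\end{split}\]
Since $h=dg$, the terms containing $\p_\nu\dot u$ cancel in $N'(0)-d\,M'(0)$. We obtain
\[
\Big(\log\frac NM\Big)'(0)=\frac{N'(0)-d\,M'(0)}{d}
=\frac1{d^2}\int_{\p\om}\phi\,h\,\big(2\,\p_\nu h-d\,h+\kappa h\big)\dv{s}.
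\]
By~\eqref{eq:key} the expression in the last bracket is at most $-\kappa h$. As $\phi h\ge0$ and
$h^2=d^2g^2$, the assertion follows.
\end{proof}

\begin{corollary}[Monotonicity]\label{cor:mono}
If $\om,\om'\in\cK$ and $\om\subset\om'$, then $d(\om')\le d(\om)$.
\end{corollary}

\begin{proof}
By regularization and Proposition~\ref{prop:eigen}(ii) we may assume that $\om,\om'\in\cK_+$, with
support functions $H\le\widetilde H$. Let $\om_t\in\cK_+$, $0\le t\le1$, have the support function
$H+t(\widetilde H-H)$. The function $t\mapsto\log d(\om_t)$ is continuous, and its upper right Dini
derivative is nonpositive on $[0,1)$ by Proposition~\ref{prop:var}. Hence it is nonincreasing.
\end{proof}

\section{Circular caps and optimality of the disk}\label{sec:caps}

\subsection{Inner disks}
A disk $B$ is called an \emph{inner disk} of $\om\in\cK$ at $y\in\p\om$ if $y\in\p B$ and
$\overline B\subset\om\cup\{y\}$. For a disk $B$, a point $y\in\p B$, and a continuous function
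$w\ge0$ on $\p B$ we define
\[
Q(w,B,y)=\frac1\pi\int_{\p B}\frac{w(z)}{|z-y|^2}\dv{s}(z)\in[0,\infty].
\]
By Fatou's lemma, $Q$ is lower semicontinuous with respect to uniform convergence of nonnegative
continuous functions on $\R^2$ and convergence of the center, the positive radius, and the point~$y$.
It serves as a stable substitute for the normal derivative.

\begin{lemma}[Normal derivatives]\label{lem:Q}
Let $u$ be the eigenfunction of $\om$ and $g=-\p_\nu u$. \\
(i) If $\om\in\cK_+$, $B\subset\om$ is a disk, and $y\in\p B\cap\p\om$, then $g(y)\ge Q(u,B,y)$. \\
(ii) If $\om\in\cK$, then at almost every $y\in\p\om$ there are inner disks $B^\delta$ of all
sufficiently small radii $\delta$, and
\[
\liminf_{\delta\to0}Q(u,B^\delta,y)\ge g(y).
\]
\end{lemma}

\begin{proof}
(i) Let $\delta$ be the radius of $B$ and $\nu=\nu(y)$. Since $u$ is superharmonic, Poisson's
formula shows for $0<\rho<\delta$ that
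\[
\frac{u(y-\rho\nu)}{\rho}\ge\frac{2\delta-\rho}{2\pi\delta}
\int_{\p B}\frac{u(z)}{|z-y+\rho\nu|^2}\dv{s}(z).
\]
We let $\rho\to0$ and apply Fatou's lemma.

(ii) Convex functions have a second order Taylor expansion almost everywhere. Hence, for almost
every $y$, the normal $\nu=\nu(y)$ exists and $B^\delta=B_\delta(y-\delta\nu)$ is an inner disk
for small $\delta$. Moreover, by the characterization of traces in \cite[Section~5.3]{EvaGar92},
for almost every $y$ the mean value of $|\nabla u+g(y)\nu|$ over $\om\cap B_r(y)$ tends to zero
as $r\to0$. We fix a point $y$ with both properties and consider
\[
U_\delta(x)=\delta^{-1}u(y+\delta x),\qquad x\in \overline{B'},\quad B'=B_1(-\nu).
\]
Then $U_\delta(0)=0$, $\nabla U_\delta\to-g(y)\nu$ in $L^1(B')$, and
$\|D^2U_\delta\|_{L^2(B')}=\|D^2u\|_{L^2(B^\delta)}\to0$. The inequalities of Poincar\'e and Sobolev
imply that $U_\delta(x)\to-g(y)\,x\cdot\nu$ uniformly on $\overline{B'}$. On $\p B'$ we have
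$-z\cdot\nu=|z|^2/2$. Since $Q(u,B^\delta,y)=Q(U_\delta,B',0)$, Fatou's lemma gives
\[
\liminf_{\delta\to0}Q(u,B^\delta,y)\ge\frac1\pi\int_{\p B'}\frac{g(y)}2\dv{s}=g(y).\qedhere
\]
\end{proof}

\subsection{Circular caps}
The next result is a version of~\eqref{eq:formal} for arbitrary convex domains.

\begin{proposition}[Cap estimate]\label{prop:cap}
Let $\om\in\cK$ have the eigenfunction $u$ and let $B$ be an inner disk of radius $\delta$ at
$y\in\p\om$. For $t\ge0$ let $\om_t$ be the convex hull of $\om$ and the disk of radius $\delta+t$
that is concentric with $B$. Then $L(\om_t)>L(\om)$ for $t>0$. For every $0<\gamma<Q(u,B,y)$ there
exists $T>0$ such that
\begin{equation}\label{eq:cap}
\log d(\om_t)-\log d(\om)\le-\gamma^2\big(L(\om_t)-L(\om)\big),\qquad 0\le t\le T.
\end{equation}
\end{proposition}

\begin{proof}
We place the origin at the center of $B$ and write $y=\delta e(\theta_0)$. The support function of
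$\om$ satisfies $H\ge\delta$. If $H(\theta)=\delta$, then $\delta e(\theta)\in\overline B$ lies on a
supporting line of $\om$ and thus equals $y$. Conversely, a supporting line at $y$ is tangent to $B$.
Hence $H$ attains its minimum $\delta$ exactly at $\theta_0$. The support function of $\om_t$ is
$H_t=\max\{H,\delta+t\}$, so that
\begin{equation}\label{eq:length}
L(\om_t)-L(\om)=\int_0^{2\pi}(\delta+t-H)_+\dv{\theta}=\int_0^t\big|\{H<\delta+\tau\}\big|\dv{\tau}.
\end{equation}
This is positive for $t>0$. Let $\om_t^\eps\in\cK_+$ be the regularization of $\om_t$. We denote its
support function by $H_t^\eps=\eta_\eps*H_t+\eps$, its eigenfunction by $u_t^\eps$, and set
$g_t^\eps=-\p_\nu u_t^\eps$. We also define
\[
I_t=\{H\le\delta+t\},\qquad I_t^\eps=\big\{\theta:[\theta-\eps,\theta+\eps]\subset I_t\big\}.
\]

\emph{Step 1.} We claim that there exists $T>0$ such that
\begin{equation}\label{eq:lower}
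g_t^\eps(\theta)\ge\gamma\qquad\text{for }0\le t\le T,\ 0<\eps\le T,\ \theta\in I_t^\eps.
\end{equation}
Otherwise there are $t_j,\eps_j\to0$ and $\theta_j\in I_{t_j}^{\eps_j}$ that violate the inequality.
Since $H(\theta_j)\le\delta+t_j$, we have $\theta_j\to\theta_0$. With $\delta_j=\delta+t_j+\eps_j$ we
have $H_{t_j}^{\eps_j}\ge\delta_j$, with equality at $\theta_j$. Hence the disk $B_j=B_{\delta_j}(0)$ is
contained in $\om_{t_j}^{\eps_j}$, and $y_j=\delta_je(\theta_j)$ is the boundary point of this domain
with normal $e(\theta_j)$. Since $\om_{t_j}^{\eps_j}\to\om$, the eigenfunctions converge uniformly to $u$.
Lemma~\ref{lem:Q}(i) and the lower semicontinuity of $Q$ give
\[
\gamma\ge\liminf_{j\to\infty}g_{t_j}^{\eps_j}(\theta_j)
\ge\liminf_{j\to\infty}Q\big(u_{t_j}^{\eps_j},B_j,y_j\big)\ge Q(u,B,y),
\]
which is a contradiction.

\emph{Step 2.} We fix $0<\eps\le T$ and $0\le t<T$. For $\tau>0$ we have
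$H_{t+\tau}\ge H_t+\tau\chi_{I_t}$, and therefore
\[
H_{t+\tau}^\eps\ge H_t^\eps+\tau\phi,\qquad\phi=\eta_\eps*\chi_{I_t}.
\]
The function $\phi$ is smooth and nonnegative, and it equals $1$ on $I_t^\eps$.
Corollary~\ref{cor:mono}, Proposition~\ref{prop:var}, and~\eqref{eq:lower} imply that
\[
D^+\log d(\om_t^\eps)\le-\int_0^{2\pi}\phi\,(g_t^\eps)^2\dv{\theta}\le-\gamma^2\,|I_t^\eps|.
\]
The function $t\mapsto\log d(\om_t^\eps)$ is continuous and $t\mapsto|I_t^\eps|$ is nondecreasing.
We apply the estimate on the subintervals of a partition, with $|I_t^\eps|$ evaluated at their
left endpoints, and pass to the limit in the Riemann sums. This yields
\[
\log d(\om_t^\eps)-\log d(\om_0^\eps)\le-\gamma^2\int_0^t|I_\tau^\eps|\dv{\tau},\qquad0\le t\le T.
\]

\emph{Step 3.} As $\eps\to0$, the left-hand side converges to $\log d(\om_t)-\log d(\om)$. Every
$\theta$ with $H(\theta)<\delta+\tau$ belongs to $I_\tau^\eps$ for small $\eps$. Fatou's lemma
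and~\eqref{eq:length} thus prove~\eqref{eq:cap}.
\end{proof}

\subsection{Optimality of the disk}
We combine the cap estimate with Lemma~\ref{lem:Q}(ii) to identify the minimizers.

\begin{theorem}[Isoperimetric inequality and strict monotonicity]\label{thm:main}
Let $\om\subset\R^2$ be a bounded convex domain. \\
(i) We have $d(\om)L(\om)\ge4\pi$, with equality if and only if $\om$ is a disk. \\
(ii) If $\om'$ is a bounded convex domain with $\om\subsetneq\om'$, then $d(\om')<d(\om)$.
\end{theorem}

\begin{proof}
(i) The product $dL$ is invariant under translations and dilations. Testing with $1-|x|^2$ on the
unit disk shows that $dL\le4\pi$ for disks. It therefore suffices to prove that a minimizer of $dL$
in $\cK$ exists, and that every minimizer is a disk and satisfies $dL\ge4\pi$.

Existence was shown in \cite{AntGaz13}, and we recall the argument. Consider a minimizing sequence
of domains that contain the origin and have perimeter $2\pi$. Payne's bound~\eqref{eq:payne}, which
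extends from $\cK_+$ to $\cK$ by continuity, shows that their widths stay away from zero. By Blaschke's
selection theorem a subsequence converges in $\cK$, and the limit is a minimizer by
Proposition~\ref{prop:eigen}(ii).

Let now $\om$ be any minimizer, with eigenfunction $u$ and perimeter $L$. Let $B$ be an inner disk at
$y\in\p\om$ and $0<\gamma<Q(u,B,y)$. For the domains $\om_t$ of Proposition~\ref{prop:cap} and small
$t>0$, the estimate~\eqref{eq:cap} and the minimality of $\om$ give
\[
\gamma^2\big(L(\om_t)-L\big)\le\log\frac{d(\om)}{d(\om_t)}\le\log\frac{L(\om_t)}{L}
\le\frac{L(\om_t)-L}{L}.
\]
Hence $Q(u,B,y)\le L^{-1/2}$ for every inner disk. Lemma~\ref{lem:Q}(ii) implies that
$g\le L^{-1/2}$ almost everywhere on $\p\om$. Since $\int_{\p\om}g^2\dv{s}=1$, we conclude that
$g=L^{-1/2}$ almost everywhere. Thus $\int_\om h\dv{x}=\int_{\p\om}g\dv{s}=L^{1/2}$. The
Cauchy--Schwarz inequality and the classical isoperimetric inequality lead to
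\[
4\pi\ge d(\om)\,L=L\int_\om h^2\dv{x}\ge\frac{L}{|\om|}\Big(\int_\om h\dv{x}\Big)^2
=\frac{L^2}{|\om|}\ge4\pi.
\]
Equality holds throughout, and $L^2=4\pi|\om|$ implies that $\om$ is a disk.

(ii) The set $\p\om\cap\om'$ is nonempty and relatively open in $\p\om$. By Lemma~\ref{lem:Q}(ii) it
contains a point $y$ with an inner disk $B$, and $Q(u,B,y)>0$ since $u>0$ in $\om$. As
$\overline B\subset\om'$, we have $\om_t\subset\om'$ for small $t>0$. Corollary~\ref{cor:mono} and
Proposition~\ref{prop:cap} give $d(\om')\le d(\om_t)<d(\om)$.
\end{proof}

The estimate for harmonic functions follows from the elementary half of Fichera's principle.

\begin{corollary}[Harmonic functions]\label{cor:harm}
If $\om\in\cK$ and $k\in H^1(\om)$ is harmonic, then~\eqref{eq:harm} holds. For $k\ne0$ equality occurs
if and only if $\om$ is a disk and $k$ is constant.
\end{corollary}

\begin{proof}
Let $v\in V(\om)$ solve $-\Delta v=k$. Since $\int_\om\nabla k\cdot\nabla v\dv{x}=0$, we have
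\[
\|k\|_{L^2(\om)}^2=-\int_{\p\om}k\,\p_\nu v\dv{s}
\le d(\om)^{-1/2}\,\|k\|_{L^2(\p\om)}\|k\|_{L^2(\om)},
\]
i.e.,
\begin{equation}\label{eq:fichera}
d(\om)\int_\om k^2\dv{x}\le\int_{\p\om}k^2\dv{s}.
\end{equation}
Theorem~\ref{thm:main} now implies~\eqref{eq:harm}. If equality holds with $k\neq0$, then $\om$ is a
disk and $v$ is a multiple of its eigenfunction. The latter is a quadratic polynomial, so $k$ is
constant. The converse is immediate.
\end{proof}

\section{Failure in other classes of domains}\label{sec:fail}
The definition~\eqref{eq:def} and the proof of~\eqref{eq:fichera} apply without change to smooth
bounded domains in $\R^n$. We use~\eqref{eq:fichera} to bound $d$ from above.

\subsection{Simply connected domains}
The failure of~\eqref{eq:main} found in \cite{BuFeGa09} does not depend on the presence of holes.

\begin{proposition}[Necessity of convexity]
The infimum of $d(\om)L(\om)$ over smooth bounded simply connected domains $\om\subset\R^2$ is zero.
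\end{proposition}

\begin{proof}
For $0<a<1$ and $m\in\mathbb N$ let $f_m(z)=z+az^{m+1}/(m+1)$ on the complex unit disk $\mathbb D$.
Since $|f_m'-1|\le a$ on $\overline{\mathbb D}$, the map $f_m$ is bi-Lipschitz there, and
$\om_m=f_m(\mathbb D)$ is smooth and simply connected. Let $M_\pm$ be the mean values of
$|1+a\zeta|^{\pm1}$ over $|\zeta|=1$, and let $K$ be harmonic in $\mathbb D$ with boundary values
$|1+a\zeta|^{-1}$. Then $K(0)=M_-$. We define a harmonic function $k_m$ on $\om_m$ by
$k_m(f_m(z))=K(z^m)$. Using $f_m'(z)=1+az^m$ we find that
\[
L(\om_m)=2\pi M_+,\qquad\int_{\p\om_m}k_m^2\dv{s}=2\pi M_-,
\]
and, by dominated convergence as $m\to\infty$,
\[
\int_{\om_m}k_m^2\dv{x}=\int_{\mathbb D}K(z^m)^2\,|1+az^m|^2\dv{x}\to\pi M_-^2.
\]
Hence~\eqref{eq:fichera} gives $\limsup_{m\to\infty}d(\om_m)L(\om_m)\le4\pi M_+/M_-$. It remains to
note that $M_+\le2$ and that $M_-\to\infty$ as $a\to1$.
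\end{proof}

\subsection{Higher dimensions}
For the unit ball $B\subset\R^n$ we have $d(B)=n$, cf.~\cite{FeGaWe05}. The scale invariant analogue
of $dL$ is $F(\om)=d(\om)\,|\p\om|^{1/(n-1)}$.

\begin{proposition}[Necessity of planarity]
If $n\ge3$, then there exist smooth convex domains $\om\subset\R^n$, arbitrarily close to $B$, with
$F(\om)<F(B)$.
\end{proposition}

\begin{proof}
Let $Y$ be a real spherical harmonic of degree $m\ge1$ such that $Y^2$ has mean value one. Then $Y$
has mean value zero and its tangential gradient has mean square $m(m+n-2)$. In polar coordinates
we set
\[
\om_\eps=\{r<1+\eps Y\},\qquad k=1-\eps\,m\,r^mY.
\]
The domain is smooth and convex for small $\eps$, and $k$ is harmonic. The surface element of
$\p\om_\eps$ relative to that of $\p B$ is
\[
1+(n-1)\eps Y+\tfrac12\eps^2\big((n-1)(n-2)Y^2+|\nabla Y|^2\big)+O(\eps^3),
\]
and on $\p\om_\eps$ we have $k^2=1-2\eps mY-\eps^2m^2Y^2+O(\eps^3)$. With
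$\alpha=\frac12(n-1)(n-2)+\frac12m(m+n-2)$ we obtain, for fixed $m$ and up to terms of order $\eps^3$,
\[\begin{split}
\frac{|\p\om_\eps|}{|\p B|}&=1+\eps^2\alpha,\\
\frac1{|\p B|}\int_{\p\om_\eps}k^2\dv{s}&=1+\eps^2\big(\alpha-m^2-2m(n-1)\big),\\
\frac1{|B|}\int_{\om_\eps}k^2\dv{x}&=1+\eps^2\Big(\frac{n(n-1)}2-2mn+\frac{nm^2}{n+2m}\Big).
\end{split}\]
Therefore~\eqref{eq:fichera} implies that $F(\om_\eps)/F(B)\le1+c_m\eps^2+O(\eps^3)$, where
\[
c_m=\frac{n\alpha}{n-1}-m^2+O(m)=-\frac{n-2}{2(n-1)}\,m^2+O(m)\qquad\text{as }m\to\infty.
\]
We fix $m$ with $c_m<0$ and then choose $\eps$ sufficiently small.
\end{proof}

\end{document}
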